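\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\gdep}{gdep}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\begin{document}
\title{Simultaneous resolutions of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
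\begin{abstract}
We extend Artin's theorem on simultaneous resolution from surfaces to projective threefolds with arbitrary singularities. Whenever a deformation can be resolved simultaneously, any resolution of least Picard number can serve as the central fibre. The deformations that can be resolved after a finite base change form a closed analytic subset of the Kuranishi space.
\end{abstract}
\maketitle

\section{Introduction}

A single complex variety can always be resolved, but the members of a family usually cannot be resolved all at once. Let $\cX\to S$ be a deformation of a projective variety $X$ over a germ of a complex space. A \emph{simultaneous resolution} consists of a resolution $W\to X$, a deformation $\cW\to S$ of $W$, and an $S$-morphism $\cW\to\cX$ extending $W\to X$. We call $W\to X$ the \emph{central fibre}. Throughout the paper $W$ is projective, while $\cX$ and $\cW$ need only be complex spaces.

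For surfaces the theory is classical. Brieskorn \cite{br} resolved deformations of rational double points after a finite base change. Artin \cite{ar} constructed a space that parametrizes simultaneous resolutions of normal surfaces, and Laufer \cite{la} found a numerical criterion in the Gorenstein case. The starting point is that $(-1)$-curves can be contracted in families, so only the minimal resolution has to be considered.

For a threefold there is in general no resolution through which all others factor. Each of the infinitely many resolutions singles out its own set of deformations, and it is not clear what the union of these sets looks like. This leads to the following questions.
\begin{enumerate}[(1)]
\item Is there one resolution that can serve as the central fibre whenever any resolution can?
\item Do the deformations that can be resolved after a finite base change form an analytic set?
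\item Can these deformations be recognized from the singularities of their fibres?
\end{enumerate}

Earlier work in dimension three concerns special resolutions or partial ones. Friedman \cite{fr} studied deformations of small resolutions, and Gross \cite{gr} those of crepant resolutions. Koll\'ar and Mori \cite{km} constructed flops, flips and minimal models in families. Their theory leads to families of terminal threefolds, which may still be singular. Imagi \cite{im} uses simultaneous resolutions over the strata of a stratification of the base, whereas the questions above also concern deformations that leave a stratum. To our knowledge, (1) and (2) have been open even for threefolds with isolated hypersurface singularities.

We answer (1) and (2) for all projective threefolds. Following H.-K. Chen \cite{ch}, a resolution is called \emph{P-minimal} if its Picard number is as small as possible.

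\begin{thm}\label{thm1}
Let $X$ be a complex projective threefold and let $\tilde X\to X$ be a P-minimal resolution. If a deformation $\cX\to S$ of $X$ has a simultaneous resolution, then it has one with central fibre $\tilde X\to X$.
\end{thm}

No base change is needed, $S$ may be non-reduced, and the singularities of $X$ are arbitrary. Let $\Def(X)$ be the Kuranishi space of $X$.

\begin{thm}\label{thm2}
Let $X$ be a complex projective threefold. There is a finite morphism of germs $\Res(X)\to\Def(X)$ with the following properties.
\begin{enumerate}[(1)]
\item The deformation induced by a morphism $S\to\Def(X)$ has a simultaneous resolution if and only if this morphism lifts to $\Res(X)$.
\item For every P-minimal resolution $\tilde X$, the completion of $\Res(X)$ pro-represents the functor of simultaneous resolutions with central fibre $\tilde X$.
\item If $X$ has rational singularities, then $\Res(X)\cong\Def(\tilde X)$.
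\end{enumerate}
\end{thm}

The image of $\Res(X)$ is a closed analytic subgerm $\Art(X)\subset\Def(X)$, which we call the \emph{Artin locus}.

\begin{cor}\label{cor1}
Let $S$ be a reduced germ and let $\cX\to S$ be induced by $S\to\Def(X)$. The following are equivalent.
\begin{enumerate}[(1)]
\item $\cX\to S$ has a simultaneous resolution after a finite surjective base change.
\item The same holds for its pull-back to every germ of a smooth curve.
\item $S$ maps into $\Art(X)$.
\end{enumerate}
Over a smooth curve, the degree of the base change can be bounded in terms of $X$ alone.
\end{cor}

Birational minimal threefolds have isomorphic deformation spaces \cite[Section 12.6]{km}. We obtain a counterpart for smooth models.

\begin{cor}\label{cor2}
Let $W$ be a smooth projective threefold that is not uniruled. Let $W'$ have the least Picard number among the smooth projective threefolds birational to $W$. Then every deformation of $W$ is fibrewise bimeromorphic to a deformation of $W'$ over the same base. If $\rho(W)=\rho(W')$, then $\Def(W)\cong\Def(W')$.
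\end{cor}

We answer question (3) for $\Q$-factorial threefolds with $cA$ points. These are the isolated singularities $xy=g(z,u)$. The plane curve germ $g=0$ is determined by the singularity, by the Mather--Yau theorem. For a threefold $X$, let $M(X)$ be the list, with repetitions and without order, of the multiplicities of all singular points of these curve germs, including the infinitely near ones.

\begin{thm}\label{thm3}
Let $X$ be a $\Q$-factorial projective threefold whose singularities are $cA$ points or terminal cyclic quotient points. A deformation $\cX\to\Delta$ over a disc has a simultaneous resolution after a finite base change if and only if $M(X_t)=M(X)$ for all small $t$.
\end{thm}

We now outline the proofs. J. A. Chen \cite{jc} resolved terminal threefolds by divisorial contractions of minimal discrepancy. H.-K. Chen \cite{ch} identified the shortest such resolutions with the P-minimal ones. He showed that every resolution can be turned into a P-minimal one by smooth blow-downs and by maps that resolve the two sides of a terminal flop. Deformations always descend along blow-downs. Maps of the second kind need not be isomorphisms in codimension one, and their factorizations involve blow-ups of curves, along which deformations need not lift.

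We avoid factoring these maps. Koll\'ar \cite{ko} proved that the two sides of a terminal flop have the same analytic singularities. We show that this remains true for their deformations over any Artinian base, so a simultaneous resolution can be carried from one side to the other by cutting and pasting. An induction on the length of the resolution, like the one used for Betti numbers in \cite{ch}, then compares all central fibres. Finiteness in Theorem \ref{thm2} comes from a separate fact: a P-minimal resolution cannot move while $X$ stays fixed.

Section \ref{spre} collects the results that we use. Flops of infinitesimal families are treated in Section \ref{sflop}, and different central fibres are compared in Section \ref{scomp}. Section \ref{srig} proves the rigidity of P-minimal resolutions. The main theorems are proved in Section \ref{smain}, and Section \ref{sfur} discusses their limits.

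\section{Preliminaries}\label{spre}

\subsection{Notations and conventions}
We work over $\C$. A threefold is a reduced and irreducible projective variety of dimension three. A resolution is a birational morphism from a smooth projective variety. It need not be an isomorphism over the smooth locus. Neighbourhoods are analytic, deformations are flat, and bases are shrunk whenever necessary. The letter $A$ denotes a local Artinian $\C$-algebra with residue field $\C$.

A \emph{flop} is a diagram $Y\to Z\leftarrow Y^+$ of small $K$-trivial contractions of relative Picard number one. Here $Y$ and $Y^+$ are terminal and $\Q$-factorial, and the transform of a relatively ample divisor on $Y$ is relatively anti-ample on $Y^+$. Then $Z$ is terminal. A \emph{terminalization} of $X$ is a birational morphism $Y\to X$ with $Y$ terminal and $\Q$-factorial and $K_Y$ nef over $X$.

\subsection{P-minimal resolutions}
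Let $Y$ be a terminal $\Q$-factorial threefold. A \emph{$w$-morphism} $Y_1\to Y$ is a $K$-negative divisorial contraction, with $Y_1$ terminal, that contracts a prime divisor of discrepancy $1/r$ to a point of Cartier index $r$. By \cite{jc}, $Y$ can be resolved by a sequence of $w$-morphisms. The least length of such a sequence is the \emph{generalized depth} $\gdep(Y)$, and a sequence of this length is a \emph{feasible resolution}. It is an isomorphism over the smooth locus. A $w$-morphism is \emph{strict} if it lowers the generalized depth by one.

A \emph{P-desingularization} of a flop $Y\dashrightarrow Y^+$ is the induced map between a feasible resolution of $Y$ and a feasible resolution of $Y^+$.

\begin{thm}[H.-K. Chen \cite{ch}]\label{chen}
Let $X$ be a threefold and let $Y$ be a terminal $\Q$-factorial threefold.
\begin{enumerate}[(1)]
\item A resolution of $X$ is P-minimal if and only if it is a feasible resolution of a terminalization of $X$.
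\item Any two strict $w$-morphisms over the same point of $Y$ are joined by a chain of strict $w$-morphisms with the following property. For consecutive members $Y_1\to Y$ and $Y_2\to Y$, there are strict $w$-morphisms $V_1\to Y_1$ and $V_2\to Y_2$ such that $V_1\dashrightarrow V_2$ is a possibly empty composition of flops over $Y$.
\item If $W$ is a resolution of $X$ and $\tilde X$ is a P-minimal one, then $W\dashrightarrow\tilde X$ is a composition of smooth blow-downs and P-desingularizations of flops, all over $X$.
\item If $Y$ is obtained from a smooth threefold $W$ by steps of the minimal model program, then the map from $W$ to some feasible resolution of $Y$ is a composition of smooth blow-downs and P-desingularizations of flops.
\item Every $w$-morphism over a $cA$ point is strict.
\end{enumerate}
\end{thm}

In \cite{ch}, part (1) is Proposition 7.3, and part (2) is Corollary 5.7 together with the equality case in the proof of Lemma 5.6. Part (3) is Theorem 1.2, whose proof is carried out over $X$. Part (4) is Corollary 7.8 with Remark 7.6, and part (5) is Corollary 5.8.

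\subsection{Deformations of birational morphisms}

\begin{lem}\label{down}
Let $f:Y\to Z$ be a birational morphism of threefolds with rational singularities. Every deformation $\cY\to S$ of $Y$ blows down to a deformation $F:\cY\to\cZ$ of $f$. This deformation is unique, commutes with base change, and satisfies $F_*\cO_\cY=\cO_\cZ$ and $R^iF_*\cO_\cY=0$ for $i>0$. If the central fibre of an $S$-morphism $\cY\to\cX$ factors through $Z$, then the morphism factors uniquely through $\cZ$.
\end{lem}

\begin{proof}
The first assertions are standard, see \cite[Proposition 11.4]{km} and \cite{wa}. For the last one, each fibre of $f$ maps to a point of $\cX$, so a neighbourhood of it maps into a coordinate chart. The coordinate functions descend because $F_*\cO_\cY=\cO_\cZ$.
\end{proof}

Fix a deformation $\cX\to B$ of $X$ over a germ $B$, and a birational morphism $Y\to X$ of threefolds. For a local Artinian $\cO_B$-algebra $A$, let $D_Y(A)$ be the set of isomorphism classes of deformations $\cY\to\cX_A$ of $Y\to X$.

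\begin{lem}\label{rep}
There is a germ $R_Y\to B$, carrying a deformation of $Y\to X$ with target $\cX\times_BR_Y$, whose completion pro-represents $D_Y$.
\end{lem}

\begin{proof}
A deformation $\cY\to\cX_A$ is an isomorphism over a dense open set. By flatness, $\cO_\cY$ has no nonzero sections with nowhere dense support. So such a deformation has no nontrivial automorphisms. Flat deformations can be glued along surjections of Artinian rings, hence $D_Y$ commutes with the corresponding fibre products.

Over $\Def(Y)\times B$, consider the relative space of morphisms from the Kuranishi family of $Y$ to $\cX$. It is open in a relative Douady space \cite{po}. Let $H$ be its germ at $Y\to X$. Since the Kuranishi family is versal, $\widehat H\to D_Y$ is formally smooth. In particular $D_Y$ has a finite-dimensional tangent space. By \cite{s1} it is pro-represented by a ring $\Lambda$, and $\widehat\cO_H$ is a power series ring over $\Lambda$. Choose $v_1,\dots,v_k\in\cO_H$ that give a basis of the relative cotangent space, and put $R_Y=(v_1=\dots=v_k=0)$. Then $\Lambda\to\widehat\cO_{R_Y}$ is an isomorphism.
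\end{proof}

\subsection{Deformations of terminal singularities}
The total space and the nearby fibres of a one-parameter deformation of a terminal threefold are terminal \cite[Chapter VI, \S5]{na}. Over Artinian rings we use the following argument of Schlessinger \cite{s2}.

\begin{lem}\label{depth}
Let $V$ be a Cohen--Macaulay complex space, let $T\subset V$ be a closed analytic subset, and let $j:V\setminus T\to V$ be the inclusion.
\begin{enumerate}[(1)]
\item If $\operatorname{codim}T\ge2$, then $\cO_\cV=j_*j^*\cO_\cV$ for every deformation $\cV$ of $V$ over $A$.
\item If $\operatorname{codim}T\ge3$, then every deformation of $V\setminus T$ over $A$ extends to $V$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $j_*j^*\cO_V=\cO_V$ in both cases, and $R^1j_*j^*\cO_V=0$ in the second. Filter $A$ by ideals with successive quotients $\C$. Induction on the length gives (1). In case (2) it shows that the direct image of the deformed structure sheaf is flat over $A$ and reduces to $\cO_V$.
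\end{proof}

By the classification of Reid and Mori \cite{mo,re}, a terminal threefold point of index $r$ is a quotient $(\varphi=0)/\mu_r$. The group acts diagonally on $\C^4_{(x,y,z,u)}$, and freely on the hypersurface outside the origin. One of the following holds.
\begin{enumerate}[(I)]
\item $\varphi=x^2-g(y,z,u)$.
\item $r\ge2$ and $\varphi=xy-g(z,u)$, where $g$ is reduced and invariant. The weights are $(a,-a,1,0)$ with $a$ prime to $r$.
\end{enumerate}

\begin{lem}\label{form}
Every deformation of a terminal point over $A$ has the same form, with $g$ replaced by a lift $G$ that has the same variables and the same weight. If $A'\to A$ is surjective and the deformation extends to $A'$, then such a presentation extends as well.
\end{lem}

\begin{proof}
The deformation of the punctured germ lifts to the \'etale $\mu_r$-cover. By Lemma \ref{depth} it extends to an equivariant deformation of the hypersurface, whose quotient is the given deformation. By induction we may assume that a presentation is given over $A/J$, where $J$ is killed by the maximal ideal. Lift the coordinates and the equation to semi-invariant ones. The unwanted terms have coefficients in $J$ and lie in the ideal $(x)$ in case (I), or $(x,y)$ in case (II). They are removed by an equivariant change of $x$, or of $x$ and $y$, that is trivial modulo $J$.
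\end{proof}

\section{Flops of infinitesimal families}\label{sflop}

Flops exist in families by \cite[Theorem 11.10]{km}. We need the additional fact that the singularities on the two sides deform in the same way. This is a relative version of \cite[Theorem 2.4]{ko}, and the involution in the first case of the proof is taken from there.

\begin{pro}\label{flop}
Let $Y\xrightarrow{f}Z\leftarrow Y^+$ be a flop and let $(\Lambda,\mathfrak m)$ be a complete local Noetherian $\C$-algebra with residue field $\C$. Let $\cY_n$ be a compatible system of deformations of $Y$ over $\Lambda/\mathfrak m^n$, with blow-downs $\cZ_n$. Then there are compatible deformations $\cY_n^+\to\cZ_n$ of $Y^+\to Z$, and compatible isomorphisms of germs
\[
(\cY_n,\Sing Y)\cong(\cY_n^+,\Sing Y^+)
\]
over $\Lambda/\mathfrak m^n$.
\end{pro}

\begin{proof}
Put $A=\Lambda/\mathfrak m^n$ and drop the index $n$. The morphism $F:\cY\to\cZ$ is an isomorphism outside finitely many points of $Z$, and there we take $\cY^+=\cZ$. So it is enough to work near one of these points $P$. Present $(\cZ,P)$ as in Lemma \ref{form}.

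\emph{Case (I).} The map $x\mapsto-x$ commutes with $\mu_r$ and defines an automorphism $\iota$ of $(\cZ,P)$. The quotient of $(Z,P)$ by $\iota$ is $\C^3/\mu_r$, which is $\Q$-factorial. Hence $D+\iota^*D$ is $\Q$-Cartier for every Weil divisor $D$ on the germ. It follows that $\iota\circ f:Y\to Z$ is the flop of $f$ near $P$. We take $\iota\circ F:\cY\to\cZ$ as $\cY^+\to\cZ$. The two total spaces are then the same over a neighbourhood of $P$.

\emph{Case (II).} Let $Z^\sharp=(xy=g)$ and $\cZ^\sharp=(xy=G)$ be the index one covers. Let $Y^\sharp\to Z^\sharp$ be the small modification induced by $Y$, with exceptional curve $C$.

We first recall the description of $Y^\sharp$ (compare \cite{ka}). An ordered factorization $g=h_1\cdots h_l$ into non-units defines a small modification of $Z^\sharp$ with charts
\begin{equation}\label{chart}
U_i=(x_iy_i=h_i),\qquad x_i=\frac{x}{h_1\cdots h_{i-1}},\quad y_i=\frac{y}{h_{i+1}\cdots h_l},
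\end{equation}
glued by $y_ix_{i+1}=1$. The transform of $\sum a_i\,(x=h_i=0)$ is Cartier. It has degree $a_{i+1}-a_i$ on the curve that joins the origins of $U_i$ and $U_{i+1}$.

The local class group of $Z^\sharp$ is generated by the divisors $(x=g_j=0)$, where $g_j$ runs through the irreducible factors of $g$. The only relation is that their sum vanishes \cite[2.2.7]{ko2}. Write the class of an $f$-ample divisor in these generators, and group the $g_j$ according to their coefficients, in increasing order. We find that $Y^\sharp$ has the form \eqref{chart}, and that the flop is obtained by reversing the order of the factors. The class is $\mu_r$-invariant, so the $h_i$ can be chosen semi-invariant. Since $g$ is invariant and reduced, it is not divisible by $z$. Thus $h_i(0,u)\ne0$, and each $h_i$ is invariant.

We now show that the factorization extends over $A$. The cover $Y^\sharp\to Y$ is \'etale outside the origins of the charts. By Lemma \ref{depth}(2), $\cY$ is the quotient of a deformation $\cY^\sharp$ of $Y^\sharp$, which agrees with $\cZ^\sharp$ outside $C$. Let $\cU_i\subset\cY^\sharp$ be the open subspace supported on $U_i$. We work over the region where $|x|,|y|<\varepsilon$ and $(z,u)$ lies in a polydisc $\Omega$ on which $|g|<\varepsilon^2$. Then each $U_i$ is Stein.

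The circle acts on $\cZ^\sharp$ and on $Y^\sharp$ by $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$. Lift $x_i$ and $y_i$ to functions $X_i$ and $Y_i$ on $\cU_i$, taking $X_1=x$ and $Y_l=y$. By Lemma \ref{depth}(1), functions on $\cU_i$ are the same as functions on $\cU_i\setminus C$. We can therefore average over $S^1\times\mu_r$ and assume that $X_i$ and $Y_i$ have the same characters as $x$ and $y$.

Both $U_i$ and $U_i\cap U_{i+1}$ map onto $\Omega$, with local sections and with annuli as general fibres. So an $S^1$-invariant holomorphic function on either of them is a function on $\Omega$. By induction on the length of $A$, the same holds in the deformation. Hence $Y_iX_{i+1}$ is an invariant unit on $\Omega$ that reduces to $1$. After dividing $Y_i$ by this unit for $i<l$, we have $Y_iX_{i+1}=1$. In the same way $H_i=X_iY_i$ is an invariant function of $(z,u)$ that lifts $h_i$, and
\[
G=xy=X_1Y_l=H_1\cdots H_l .
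\]
The map $\cU_i\to(X_iY_i=H_i)$ is an open embedding, because both spaces are flat and it is an open embedding on the central fibres.

Apply the construction \eqref{chart} to the reversed factorization $G=H_l\cdots H_1$, and divide by $\mu_r$. This gives a deformation $\cY^+\to\cZ$ of the flop. The singular points of $Y$ and $Y^+$ over $P$ are the images of the origins of the charts. On both sides the germs of the deformation at these points are
\[
(XY=H_i(z,u))\big/\tfrac1r(a,-a,1,0),\qquad i=1,\dots,l.
\]

Finally, the presentation of $\cZ$ and the functions $X_i$, $Y_i$ can be chosen to extend those already chosen modulo $\mathfrak m^{n-1}$. So the constructions are compatible as $n$ varies.
\end{proof}

\section{Comparing different central fibres}\label{scomp}

In this section $X$ is a threefold and $\cX\to B$ is a fixed deformation. We compare the functors $D_W$ for different resolutions $W$.

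\begin{lem}\label{transfer}
Let $Y\to Z\leftarrow Y^+$ be a flop over $X$. Then $\gdep(Y)=\gdep(Y^+)$. For every feasible resolution $W$ of $Y$, there is a feasible resolution $W^+$ of $Y^+$ with $D_W\cong D_{W^+}$.
\end{lem}

\begin{proof}
An element $\cY\to\cX_A$ of $D_Y(A)$ factors through its blow-down $\cZ$, by Lemma \ref{down}. Proposition \ref{flop} then gives an element of $D_{Y^+}(A)$. By Lemma \ref{depth}(1), this element is determined by its restriction to the complement of the flopped curves, so it does not depend on any choice. Exchanging the two sides gives the inverse construction. Hence $D_Y\cong D_{Y^+}$.

Apply Proposition \ref{flop} to the universal formal family of Lemma \ref{rep}. Pulling back the resulting isomorphisms, we obtain
\begin{equation}\label{iso}
(\cY,\Sing Y)\cong(\cY^+,\Sing Y^+)
\end{equation}
for all $\cY\in D_Y(A)$, naturally in $A$.

A $w$-morphism is the blow-up of an ideal cosupported at a singular point, and its defining conditions depend only on the analytic germ there. So for $A=\C$, the isomorphism \eqref{iso} matches the sequences of $w$-morphisms over $Y$ with those over $Y^+$. This proves that the generalized depths agree, and it takes $W$ to a feasible resolution $W^+$.

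By Lemma \ref{down}, an element of $D_W(A)$ is an element $\cY$ of $D_Y(A)$ together with a deformation $\cW\to\cY$ of $W\to Y$. Such a deformation is an isomorphism outside $\Sing Y$. Giving it is therefore the same as giving it over the germ $(\cY,\Sing Y)$. The same description applies to $W^+$, so \eqref{iso} induces $D_W\cong D_{W^+}$.
\end{proof}

\begin{lem}\label{feasible}
Let $Y\to X$ be a birational morphism with $Y$ terminal and $\Q$-factorial. If $W$ and $W'$ are feasible resolutions of $Y$, then $D_W\cong D_{W'}$.
\end{lem}

\begin{proof}
We use induction on $\gdep(Y)$. If it is zero, then $W=Y=W'$. Otherwise $W$ and $W'$ are feasible resolutions of $Y_1$ and $Y_2$, for two strict $w$-morphisms $Y_i\to Y$. By induction, all feasible resolutions of $Y_i$ have isomorphic functors. So it is enough to find one feasible resolution of $Y_1$ and one of $Y_2$ whose functors are isomorphic.

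If the two centres are different points, then $Y_1\times_YY_2$ is a strict $w$-morphism over both $Y_1$ and $Y_2$. Any feasible resolution of it serves for both.

If the centres coincide, we may assume that $Y_1$ and $Y_2$ are consecutive members of the chain in Theorem \ref{chen}(2). Apply Lemma \ref{transfer} along the flops $V_1\dashrightarrow V_2$. We get feasible resolutions of $V_1$ and $V_2$ with isomorphic functors. Since $V_i\to Y_i$ is strict, these are feasible resolutions of $Y_1$ and $Y_2$.
\end{proof}

\begin{pro}\label{compare}
Let $W$ be a resolution of $X$ and let $\tilde X$ be a P-minimal one. There is a natural transformation $D_W\to D_{\tilde X}$, which is an isomorphism if $W$ is P-minimal.
\end{pro}

\begin{proof}
Use the factorization in Theorem \ref{chen}(3). A smooth blow-down induces a natural transformation by Lemma \ref{down}. A P-desingularization of a flop induces an isomorphism by Lemmas \ref{transfer} and \ref{feasible}. It also preserves the Picard number, by Lemma \ref{transfer}. So no blow-down occurs if $W$ is P-minimal.
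\end{proof}

\section{Rigidity of P-minimal resolutions}\label{srig}

The aim of this section is the following statement.

\begin{pro}\label{rigid}
Let $\tilde X\to X$ be a P-minimal resolution. Every simultaneous resolution $\cW\to X\times\Delta$ with central fibre $\tilde X$ is isomorphic to $\tilde X\times\Delta$ over $X\times\Delta$.
\end{pro}

We first show that it suffices to control the exceptional divisors.

\begin{lem}\label{product}
Let $f:Y\to Z$ be a birational morphism of threefolds with rational singularities, and let $F:\cY\to Z\times\Delta$ be a deformation of $f$. Assume that there is a resolution $V\to Z$ such that every $F$-exceptional prime divisor is the transform of $E\times\Delta$ for some prime divisor $E\subset V$. Then $\cY\cong Y\times\Delta$ over $Z\times\Delta$.
\end{lem}

\begin{proof}
Such an isomorphism is unique if it exists. So we may work over a small Stein neighbourhood $U$ of a point of $Z$. Since $R^2F_*\cO_\cY=R^1f_*\cO_Y=0$, the exponential sequence shows that an $f$-ample line bundle extends to a line bundle $\cL$ over $U\times\Delta$. After shrinking, $\cL$ is $F$-ample.

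Let $V_U$ be the preimage of $U$ in $V$. Since $Z$ has rational singularities, the structure sheaves of $V_U$ and $V_U\times\Delta$ have no higher cohomology. The Picard groups of both manifolds are therefore equal to $H^2(V_U,\Z)$. Hence every divisor on $V_U\times\Delta$ is linearly equivalent to a divisor of the form $D\times\Delta$.

Every prime divisor of $\cY$ appears on $V\times\Delta$. Thus $\cL$ has a meromorphic section whose divisor involves only transforms of divisors $E\times\Delta$. With this section, $F_*\cL^k$ becomes a sheaf of meromorphic functions on $U\times\Delta$. It is defined by lower bounds on the orders along finitely many divisors $E\times\Delta$, and by regularity along all other prime divisors of $U\times\Delta$. So it is the pull-back of a fractional ideal on $U$.

For large $k$, the space $\cY$ is the blow-up of this fractional ideal. It is therefore a product with $\Delta$, and the other factor is its central fibre.
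\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
By Theorem \ref{chen}(1) and the base point free theorem, there is a factorization
\[
\tilde X=Y_n\to\dots\to Y_1\to Y_0\to X^c\to X .
\]
Here $Y_{i+1}\to Y_i$ is a $w$-morphism, $Y_0$ is a terminalization, and $X^c$ is the relative canonical model. By Lemma \ref{down}, $\cW$ blows down to deformations $\cY_i$ and $\cX^c$ over $X\times\Delta$. The $\cY_i$ are terminal. We show that these deformations are products, starting from the bottom.

A Cartier multiple of $K_{Y_0}$ is trivial locally over $X^c$. Local trivializations extend to $\cY_0$, because the first direct image of the structure sheaf vanishes. Hence $\cY_0\to\cX^c$ is crepant, and $\cX^c$ has canonical singularities. The divisor $K_{\cX^c}$ is ample over $X\times\Delta$, since this is an open condition. By the uniqueness of relative canonical models, $\cX^c\cong X^c\times\Delta$.

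The exceptional divisors of $\cY_0\to X^c\times\Delta$ have discrepancy zero. All divisors of discrepancy zero appear on the crepant terminal model $Y_0\times\Delta$. Lemma \ref{product} gives $\cY_0\cong Y_0\times\Delta$.

Now assume that $\cY_i=Y_i\times\Delta$. Let $Y_{i+1}\to Y_i$ contract $E$ to a point $P$ of index $r$. For $F:\cY_{i+1}\to\cY_i$, write
\[
K_{\cY_{i+1}}=F^*K_{\cY_i}+\sum a_j\cE_j,\qquad a_j>0 .
\]
Each $\cE_j$ meets the central fibre within $E$, and $\cY_{i+1}$ is smooth at a general point of $E$. Restricting to the central fibre gives $\sum a_jm_j=1/r$ for some positive integers $m_j$. So $a_j\le1$.

The centre $F(\cE_j)$ meets $Y_i\times\{0\}$ only at $P$, so it is a curve. A divisor centred at a curve in a smooth fourfold has discrepancy at least two. Hence $F(\cE_j)=P\times\Delta$. Choose a resolution $V\to Y_i$ whose fibre over $P$ is a divisor. The centre of $\cE_j$ on $V\times\Delta$ lies in some $E'\times\Delta$, where $E'$ has positive discrepancy. If this centre had codimension at least two, we would have $a_j>1$. So $\cE_j$ is the transform of $E'\times\Delta$. By Lemma \ref{product}, $\cY_{i+1}\cong Y_{i+1}\times\Delta$.
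\end{proof}

\section{Simultaneous resolutions of threefolds}\label{smain}

We use Artin's approximation theorem \cite{ar2} in the following form. If $S$ and $R$ are germs over $B$ and there is a $B$-morphism between their completions, then there is a $B$-morphism $S\to R$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $B=S$. A simultaneous resolution with central fibre $W$ gives compatible elements of $D_W(\cO_S/\mathfrak m^n)$. By Proposition \ref{compare} and Lemma \ref{rep}, these give a formal section of $R_{\tilde X}\to S$. Hence there is an analytic section. Pull back the family on $R_{\tilde X}$ along it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $B=\Def(X)$, choose a P-minimal resolution $\pi:\tilde X\to X$, and put $\Res(X)=R_{\tilde X}$. Statement (2) follows from Proposition \ref{compare}. If $S\to B$ lifts to $\Res(X)$, we obtain a simultaneous resolution by pull-back. Conversely, a simultaneous resolution over $S$ gives a formal lift by Proposition \ref{compare}, and hence an analytic lift. This proves (1).

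Let $\Delta\to\Res(X)$ be an arc in the fibre over the origin of $B$. It defines a simultaneous resolution of $X\times\Delta$, which is trivial by Proposition \ref{rigid}. By pro-representability the arc is constant to every order, so it is constant. The fibre therefore has dimension zero, and $\Res(X)\to B$ is finite.

Assume now that $X$ has rational singularities. Consider a point of $\Res(X)$ with values in $A$, and an extension of the corresponding deformation of $\tilde X$ along a surjection $A'\to A$. The extension blows down to an extension of $\cX_A$. By the versality of $\Def(X)$, it comes from an extension of the given point. So the family on $\Res(X)$ is a formally versal deformation of $\tilde X$.

It remains to show that its Kodaira--Spencer map is injective. Take a tangent vector in the kernel. Its blow-down is trivial, so it maps to zero in $\Def(X)$. It is thus a first order deformation of $\pi$ with fixed source and target. This is given by a derivation $\cO_X\to\pi_*\cO_{\tilde X}=\cO_X$, that is, by a vector field $\xi$ on $X$. Proposition \ref{rigid}, applied to the family $\exp(t\xi)\circ\pi$, shows that this deformation is trivial. This proves (3).
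\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Condition (1) implies (2), because arcs lift to a finite cover after a finite base change. If (3) fails, then some arc in $S$ does not map into $\Art(X)$, since $S$ is reduced and $\Art(X)$ is analytic. Then (2) fails by Theorem \ref{thm2}(1). If (3) holds, then $S\times_{\Def(X)}\Res(X)\to S$ is finite and surjective, which gives (1).

Let $\ell$ be the length of the central fibre of $\Res(X)\to\Def(X)$. If $S$ is a smooth curve, take a component of the fibre product that dominates $S$. Its normalization has degree at most $\ell$ over $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Run minimal model programs on $W$ and on $W'$, and apply Theorem \ref{chen}(4) to both. No blow-down occurs for $W'$, since its Picard number is least. The two minimal models are connected by flops \cite{ko}. By Theorem \ref{chen}(1), we can therefore go from $W$ to $W'$ by steps of two kinds. The first kind is a smooth blow-down. The second replaces a P-minimal resolution of a terminal threefold $Z$ by another P-minimal resolution of $Z$.

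Deformations descend along a step of the first kind by Lemma \ref{down}. For a step of the second kind, blow the deformation down to one of $Z$ and apply Theorem \ref{thm1}. In both cases the nearby fibres remain bimeromorphic. If $\rho(W)=\rho(W')$, then only steps of the second kind occur. These preserve the Kuranishi space by Theorem \ref{thm2}(3).
\end{proof}

For the last theorem we recall the $w$-morphisms over a $cA$ point. By Kawakita's classification \cite{k1,k2}, each of them is the weighted blow-up of $xy=g(z,u)$, in suitable coordinates, with weights $(b,c,1,1)$. Here $b+c$ is the multiplicity $m$ of $g$. The exceptional divisor satisfies
\begin{equation}\label{cube}
E^3=\frac{b+c}{bc}=\frac1b+\frac1c .
\end{equation}
The $x$-chart and the $y$-chart contain only cyclic quotient singularities. In the other two charts the equation is $x'y'=g'$, where $g'$ is the strict transform of $g$ under the blow-up of the origin of the $(z,u)$-plane. So this weighted blow-up removes one entry $m$ from the list $M$ and leaves the others unchanged.

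\begin{proof}[Proof of Theorem \ref{thm3}]
The family is locally trivial at the quotient points \cite{s2}. At a $cA$ point it has the form $xy=G(z,u,t)$. We use induction on the number of entries of $M(X)$. If $M(X)$ is empty, then both conditions hold.

Assume that $M(X_t)=M(X)$, and let $m$ be the largest entry. Multiplicities do not increase under blow-ups, so for every $t$ one of the curves $G(z,u,t)=0$ has a point of multiplicity $m$. After a finite base change, such points form a section, which we may take to be $z=u=0$. The multiplicity along this section is exactly $m$, also for $t=0$. Let $\cY\to\cX$ be the weighted blow-up of the section with weights $(1,m-1,1,1)$. Its fibres are the weighted blow-ups of the $X_t$. Thus $M(Y_t)$ is constant and has one entry fewer. By induction $\cY$, and hence $\cX$, has a simultaneous resolution after a finite base change.

Conversely, assume that $\cX$ has a simultaneous resolution, after making the base change. Let $P\in X$ be a $cA$ point whose curve has multiplicity $m$. Let $Y\to X$ be the weighted blow-up of $P$ with weights $(1,m-1,1,1)$ and exceptional divisor $E$. By Theorem \ref{chen}(1) and (5), some P-minimal resolution of $X$ factors through $Y$. Theorem \ref{thm1} and Lemma \ref{down} give a deformation $F:\cY\to\cX$ of $Y\to X$ such that $\cY$ has a simultaneous resolution. By induction, $M(Y_t)=M(Y)$.

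Near $P$ the total space $\cX$ is Gorenstein and terminal. So $K_\cY-F^*K_\cX$ is a positive integral combination of the exceptional divisors, and it restricts to $E$ on the central fibre. It is therefore a single prime divisor $\cE$, whose fibres $E_t$ are prime divisors. The image of $\cE$ is a curve, and $-\cE$ is $F$-ample. It follows that $Y_t\to X_t$ is a divisorial contraction of discrepancy one to a point. This point is singular, and hence of type $cA$. Let $(b,c,1,1)$ be the weights. Intersection numbers are constant in the family, so \eqref{cube} gives
\[
\frac1b+\frac1c=E_t^3=E^3=1+\frac1{m-1}.
\]
The right side is greater than one, so $\{b,c\}=\{1,m-1\}$. Thus $M(X_t)$ is obtained from $M(Y_t)$ by adding the entry $m$. We conclude that $M(X_t)=M(X)$.
\end{proof}

\section{Further discussion}\label{sfur}

\subsection{Comparison with equisingularity}
The Artin locus can be larger than the stratum on which the Milnor number is constant.

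\begin{eg}
For the $A_k$ point $xy=z^2-u^{k+1}$, the list $M$ consists of $\lfloor(k+1)/2\rfloor$ entries equal to $2$. Suppose that this is the only singular point of a $\Q$-factorial threefold, and that it deforms to points of types $A_{k_1},\dots,A_{k_s}$. By Theorem \ref{thm3}, the family can be resolved after a finite base change exactly when
\[
\sum_{j=1}^s\left\lfloor\frac{k_j+1}{2}\right\rfloor=\left\lfloor\frac{k+1}{2}\right\rfloor .
\]
For instance, this holds when an $A_2$ point deforms to a node, although an $A_2$ point has no small resolution.
\end{eg}

\subsection{Non-projective central fibres}
The projectivity of the central fibre is an essential part of our definition. Suppose that a $\Q$-factorial threefold has one singular point, and that this point deforms as $xy=zu(z+u-t)$. The list $M$ changes from $(3)$ to $(2,2,2)$, so there is no simultaneous resolution in our sense. On the other hand, the charts \eqref{chart} give a smooth family of small modifications. Its central fibre is a Moishezon manifold that is not projective. We do not know whether Theorem \ref{thm2} has an analogue that allows such central fibres.

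\subsection{Nearby fibres and higher dimensions}
Theorem \ref{thm1} makes the central fibre P-minimal, but it does not say that the nearby fibres are P-minimal. This raises the question whether the generalized depth is constant in a family of $\Q$-factorial terminal threefolds that has a simultaneous resolution. We leave this question open.

In higher dimensions our argument does not apply, because terminal flops may change the singularities and no analogue of Theorem \ref{chen} is available.

\end{document}
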